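\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Critical Measures and the Riesz Transform]{Critical Measures and the Riesz Transform: Coulomb equilibrium implies regularity in higher dimensions}
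\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\mu$ be a finite measure in $\ree$, $n\ge2$, with $\mu(B(x,r))\le\Lambda r^n$ for all balls. Suppose that $\mu$ is a critical point, not necessarily a minimizer, of the Coulomb energy in a $C^3$ external field $Q$. Then $\mu$ is the sum of an absolutely continuous measure and of a measure with continuous density on a $C^{1,\alpha}$ hypersurface. If $Q$ is harmonic, the support is an analytic hypersurface outside a closed set of dimension at most $n-1$, and the density is H\"older continuous of order $1/2$. Both exponents are optimal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the 1980s Stahl \cite{St}, and Gonchar and Rakhmanov \cite{GR}, were led by problems of rational approximation to planar distributions of charge which are in equilibrium without minimizing the energy. Mart\'{\i}nez-Finkelshtein and Rakhmanov \cite{MR} later studied {\it critical measures}, whose energy is stationary under all smooth displacements. For external fields created by point charges, they showed that such measures live on analytic arcs, the trajectories of a quadratic differential. The same stationarity condition governs limiting vorticities in Ginzburg-Landau theory \cite{SS}, whose regularity is investigated in \cite{Le}, \cite{R}. The planar theory rests on one fact: in a harmonic external field, the square of the complex gradient of the total potential is holomorphic.

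This fact has no counterpart in three or more dimensions. There, to our knowledge, the local structure of critical measures has been understood only under additional hypotheses. Local minimizers solve an obstacle problem \cite{CDM}; see also \cite{BCLR} for the question of which dimensions their supports may have. If the total potential has a sign and vanishes on the support, then Almgren's monotonicity formula is available \cite{CL}, \cite{TT}. In general, however, the potential may take many different values on the support, and it was not known whether part of the mass can be carried by a set of fractional dimension.

We settle this problem for measures with $n$-dimensional growth. Let $\Gamma(x)=-c_n|x|^{1-n}$ satisfy $\Delta\Gamma=\delta_0$ in $\ree$, so that $K:=\nabla\Gamma$ is a positive multiple of the Riesz kernel $x/|x|^{n+1}$. A finite measure $\mu$ is {\it critical} in an open set $D$, for the energy $-\frac12\iint\Gamma(x-y)\,d\mu\,d\mu+\int Q\,d\mu$, if
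\begin{equation}\label{critical}
\frac12\iint K(x-y)\cdot\big(X(x)-X(y)\big)\,d\mu(x)\,d\mu(y)=\int\nabla Q\cdot X\,d\mu
\end{equation}
for all $X\in C_0^\infty(D;\ree)$. This is the weak form of the statement that the Riesz transform of $\mu$ equals $\nabla Q$ on $D\cap\supp\mu$.

\begin{theorem}\label{theor:main}
Let $D\subset\ree$, $n\ge2$, be open, and let $Q\in C^3(D)$. Let $\mu$ be a finite measure on $\ree$ which satisfies \eqref{critical} and
\begin{equation}\label{growth}
\mu(B(x,r))\le\Lambda r^n,\qquad x\in\ree,\ r>0.
\end{equation}
Then $u:=\Gamma*\mu-Q$ is locally Lipschitz in $D$, and $\nabla u\otimes\nabla u$ has a continuous representative. Set
$$\theta:=2|\nabla u|,\qquad Z:=\{x\in D:\theta(x)=0\},\qquad \Sigma:=(D\cap\supp\mu)\setminus Z.$$
Then $\theta\in C(D)\cap W^{1,2}_\loc(D)$, the set $\Sigma$ is an embedded hypersurface of class $C^{1,\alpha}$ for every $\alpha<1$, the function $u$ is locally constant on $\Sigma$, and
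\begin{equation}\label{structure}
\mu=\theta\,H^n\big|_\Sigma+1_Z\,\Delta Q\,dx\qquad\text{in }D.
\end{equation}
\end{theorem}

Both terms in \eqref{structure} occur: for $Q=|x|^2/2$, suitable uniform distributions on a sphere and on a ball are critical. With $Q=\Phi*\mu$, the theorem applies to compactly supported steady states, satisfying \eqref{growth}, of the aggregation equation with Newtonian repulsion and a $C^3$ attractive potential $\Phi$. For harmonic fields we recover the full planar picture.

\begin{theorem}\label{theor:harmonic}
Suppose in addition that $Q$ is harmonic, $D$ is connected, and $\mu(D)>0$. Then $\Sigma$ is real analytic, $\mu(Z)=0$, $\theta$ is subharmonic, and $Z$ has Hausdorff dimension at most $n-1$. Moreover, if $B(x_0,4r)\subset D$, then for a.e.\ $x,y\in B(x_0,r)$,
\begin{equation}\label{holder}
\min_\pm|\nabla u(x)\pm\nabla u(y)|\le C_n\Big(\frac{|x-y|}r\Big)^{1/2}\fint_{B(x_0,4r)}|\nabla u|.
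\end{equation}
\end{theorem}

In harmonic analysis, measures whose Riesz transform is constant on the support are called {\it reflectionless} (cf.\ Definition \ref{def:refl}). Jaye and Nazarov \cite[Question 1.2(b)]{JN2} asked whether the Ahlfors-David regular ones are flat; see \cite{To} for related questions. In codimension one, estimate \eqref{holder} identifies the exact rate of growth at which flatness fails, with no lower bound on the measure.

\begin{corollary}\label{cor:refl}
Let $\mu\ne0$ be a reflectionless measure in $\ree$, $n\ge2$, whose restriction to each ball satisfies \eqref{growth}, with a constant that may depend on the ball. If $\mu(B(0,R))=o(R^{n+1/2})$ as $R\to\infty$, then $\mu$ is a constant multiple of $H^n$ on a hyperplane.
\end{corollary}

One example shows that these exponents are optimal. Write $x_1+ix_2=\rho e^{i\vartheta}$, $0\le\vartheta<2\pi$, and let $u=\rho^{3/2}\sin(3\vartheta/2)$. Then $\mu=\Delta u$ is $3x_1^{1/2}H^n$ on the half-plane $\{x_2=0,\,x_1>0\}$. This measure is reflectionless, $Z$ has dimension $n-1$, $\theta=3\rho^{1/2}$, and $\mu(B(0,R))=cR^{n+1/2}$.

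Since $\mu=\Delta u+\Delta Q$, a local form of \eqref{growth} is necessary for $u$ to be locally Lipschitz. We do not know whether, as in the plane, it is automatic for critical measures of finite energy. We also prove nothing about Riesz kernels of codimension greater than one.

Our approach is based on an idea of Hofmann, Martell and Mayboroda \cite{HMM}. The Riesz transform $V$ of a measure is harmonic off the support, so that $\Delta|V|^2=2|\nabla V|^2$ there. Integration against a Green function thus turns a pointwise bound for $V$ into a square function estimate, and in \cite{HMM} geometric information is then extracted from the regions where the square function is small. We use this mechanism with the {\it best} pointwise bound. If $\sup|V|=1$, the Green potential of $|\nabla V|^2$ is controlled by the deficit $1-|V|^2$, and we deduce that the direction of $V$ oscillates by much less than the deficit would suggest. An induction on the size of the deficit then shows that it does not oscillate at all. No monotonicity formula enters the proof of Theorem \ref{theor:main}.

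Several other ingredients have known sources. Blowing up where the gradient is nearly maximal is a device used by Lewis and Vogel \cite{LV}. The stress-energy formulation is that of \cite{SS}. Lemmas \ref{lemma:Lip} and \ref{lemma:collapse} are local versions of the Cotlar type estimate and of the Collapse Lemma of \cite{JN1}. Lemma \ref{lemma:prop} is a dual form of the Hopf-Bony propagation principle \cite{Bo}, and our use of a divergence free tensor to rule out concentration is in the spirit of Allard \cite{All}. In the harmonic case, Theorem \ref{theor:main} exhibits $\pm\nabla u$ as a two-valued harmonic form of the kind studied by Taubes \cite{Ta}, and Theorem \ref{theor:harmonic} then follows by the methods of Almgren and Federer (see \cite{DLS}, \cite{Si}). Among related work on the Riesz transform, we mention the solution of the David-Semmes problem in codimension one \cite{NToV}, its announced solution in higher codimension \cite{O}, and the recent rigidity results for reflectionless measures in \cite{CLL}. None of these is used here.

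\subsection{Notation and Definitions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.2cm}

\item We write $d:=n+1$ and $B_r:=B(0,r)$. Balls are open, and measures are non-negative. The letter $C$ denotes constants which may vary from line to line. They depend only on $n$, unless a subscript or the context indicates otherwise.

\item For $\xi\in\ree$ we write $\xi=(\xi',\xi_d)$. Repeated indices $i,l$ are summed from $1$ to $n$. The component of $\xi$ orthogonal to a unit vector $e$ is $\xi^{\perp e}$.

\item The stress-energy tensor is $T(\xi):=2\,\xi\otimes\xi-|\xi|^2I$.

\item Given $u$, we set $V:=\nabla u$ and $u_{x,r}(y):=(u(x+ry)-u(x))/r$. We further set
$$M(x,r):=\fint_{B(x,r)}V\otimes V,\qquad m(x,r):=\fint_{B(x,r)}|V|^2,$$
and we define the {\bf deficit} and the {\bf tilt} of $B(x,r)$ by
$$q(x,r):=1-m(x,r),\qquad \tau(x,r):=\min_{|e|=1}\fint_{B(x,r)}|V^{\perp e}|^2.$$
Objects associated with a function $u_j$ carry the subscript $j$.

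\end{list}

\begin{definition}({\bf Solutions}).
Let $f$ be locally Lipschitz in $D$. We say that $u\in W^{1,2}_\loc(D)$ is a solution with source $f$ if, in the sense of distributions,
\begin{equation}\label{system}
\mu:=\Delta u+f\ge0,\qquad \dv T(V)=-2fV.
\end{equation}
We denote by $\s_\eta(D)$ the class of solutions with $|V|\le1$ and $|f|\le\eta$.
\end{definition}

Positive multiples of solutions are solutions. If $u\in\s_\eta(B(x,r))$, then $u_{x,r}\in\s_{\eta r}(B_1)$, and testing $\Delta u$ against a cut-off gives $\mu(B(x,r))\le C(1+\eta r)r^n$.

\begin{definition}({\bf Flat solutions}).
We say that $u$ is flat, with slope $a\ge0$, if $V=a\sgn(x\cdot e-t)\,e$ for some unit vector $e$ and some $t\in[-\infty,\infty]$. The (possibly empty) set $\{x\cdot e=t\}$ is called the fold.
\end{definition}

Suppose that $u\in\s_0(D)$, where $D$ is a ball or $\ree$, and that $V^{\perp e}=0$. Then $u$ is a convex function of $x\cdot e$, and $|V|$ is constant by \eqref{system}. Thus $u$ is flat.

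\begin{definition}\label{def:refl}({\bf Reflectionless measures}).
Let $\mu$ satisfy \eqref{growth} locally, as in Corollary \ref{cor:refl}, and suppose that $\int_{|y|\ge1}|y|^{-n-1}d\mu<\infty$. Following \cite{JN1}, we call $\mu$ reflectionless if
\begin{multline}\label{refl}
\frac12\iint_{B_R\times B_R}K(x-y)\big(\varphi(x)-\varphi(y)\big)\,d\mu(x)\,d\mu(y)\\
+\int\varphi(x)\int_{|y|\ge R}\big(K(x-y)-K(-y)\big)\,d\mu(y)\,d\mu(x)=0
\end{multline}
for every $R$ and every Lipschitz $\varphi$, compactly supported in $B_R$, with $\int\varphi\,d\mu=0$.
\end{definition}

\section{Proof of Theorem \ref{theor:main}}

\subsection{Preliminaries}

\subsubsection{The stress-energy tensor}

Let $\nu$ be a finite measure satisfying \eqref{growth}, and let $W:=K*\nu$. Splitting the integral at $|x-y|=(\|\nu\|/\Lambda)^{1/n}$, we find that
\begin{equation}\label{energy}
\int|W|^2=\iint|\Gamma(x-y)|\,d\nu\,d\nu\le C\Lambda^{1-1/n}\|\nu\|^{1+1/n}.
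\end{equation}
Moreover, for every test field $X$,
\begin{equation}\label{self}
\langle\dv T(W),X\rangle=\iint K(x-y)\cdot\big(X(x)-X(y)\big)\,d\nu\,d\nu.
\end{equation}
For smooth $\nu$ this follows from $\dv T(W)=2W\nu$. The general case follows by mollification, since by \eqref{growth} the region $|x-y|<s$ contributes $O(s)$, uniformly. If $h\in C^2$, then expanding the quadratic form $T$ gives
\begin{equation}\label{cross}
\dv T(W+\nabla h)=\dv T(W)+2\nabla h\,\nu+2\Delta h\,(W+\nabla h).
\end{equation}
Taking $\nu=\mu$ and $h=-Q$, we see that \eqref{critical} says precisely that $\Gamma*\mu-Q$ is a solution with source $f=\Delta Q$.

Now let $u$ be any solution, and let $B\subset D$ be a ball such that $\nu:=\mu|_B$ satisfies \eqref{growth}. In $B$ we have $P:=V-K*\nu=\nabla h$, where $\Delta h=-f$, so that $h\in C^2(B)$. By \eqref{system} and \eqref{cross}, $2P\mu=-\dv T(K*\nu)$ in $B$. Hence, by \eqref{energy},
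\begin{equation}\label{force}
\Big|\int\varphi\,P\,d\mu\Big|\le C\Lambda^{1-1/n}\,\|\nabla\varphi\|_\infty\,\mu(B)^{1+1/n},\qquad\varphi\in C_0^\infty(B).
\end{equation}

In the next two lemmas we fix a point $x$ and a radius $r_0$, and we write $r_k:=4^{-k}r_0$ and $\delta_k:=r_k^{-n}\mu(B(x,r_k))$. We let $P_k$ be the field $P$ of the ball $B(x,r_k)$, so that
\begin{equation}\label{Pk}
|P_{k+1}-P_k|\le C\delta_k\quad\text{in }B(x,r_{k+1}/2).
\end{equation}
We apply \eqref{force} with a cut-off $\varphi\ge0$ which equals $1$ on $B(x,r_{k+1})$, is supported in $B(x,r_k/2)$, and has $|\nabla\varphi|\le C/r_k$.

\begin{lemma}\label{lemma:Lip}
Under the hypotheses of Theorem \ref{theor:main}, $u$ is locally Lipschitz.
\end{lemma}

\begin{proof}
Let $x$ range over a compact subset of $D$, and fix $r_0$ small. Constants may depend on the data, but not on $x$ or $k$. Then $|P_0(x)|\le C$, and by \eqref{growth} the oscillation of $P_k$ in $B(x,r_k/2)$ is at most $C$. Call $k$ good if $k=0$ or $\delta_{k+1}>\delta_k/4$. By \eqref{force}, $|P_k(x)|\le C$ for every good $k$. Along a string of indices which are not good, the numbers $\delta_k\le\Lambda$ decay geometrically. Therefore \eqref{Pk} gives $|P_k(x)|\le C$ for all $k$. Finally, $P_k(x)\to V(x)$ for a.e.\ $x$.
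\end{proof}

\subsubsection{Collapse and compactness}

\begin{lemma}\label{lemma:collapse}
For each $a>0$ there is an $\eps>0$ with the following property. If $u\in\s_\eps(B_1)$ and $\int_{B_1}|V-p|^2\le\eps$, for some constant vector $p$ with $|p|\ge a$, then $\mu(B_{1/2})=0$.
\end{lemma}

\begin{proof}
Let $x\in B_{1/2}$ and $r_0=1/4$. Since $\mu=\dv(V-p)+f$, we have $\delta_0\le C\sqrt\eps$. By \eqref{energy}, $P_0-p$ is small in $L^2(B(x,r_0))$. It is the gradient of a function with Laplacian $-f$, so $|P_0-p|\le a/4$ in $B(x,r_0/2)$ if $\eps$ is small. As long as $|P_k-p|\le a/2$ in $B(x,r_k/2)$, \eqref{force} yields $\delta_{k+1}\le Ca^{-1}\delta_k^{1+1/n}$. By induction and \eqref{Pk}, for small $\eps$ this remains so for all $k$, and $\delta_{k+1}\le\delta_k/8$. Thus $\mu(B(x,r_k))=o(r_k^{n+1})$, uniformly in $x\in B_{1/2}$, and the lemma follows by covering.
\end{proof}

\begin{lemma}\label{lemma:compact}
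Let $u_j\in\s_{\eta_j}(D)$, with $D$ connected and $\eta_j\to0$. Then, after adding constants and passing to a subsequence, $u_j\to u\in\s_0(D)$ locally uniformly, and $V_j\to V$ in $L^2_\loc$. If $u$ is flat with positive slope, then on each compact set disjoint from the fold, $\mu_j=0$ for large $j$, and $V_j\to V$ uniformly.
\end{lemma}

\begin{proof}
Let $u$ be a locally uniform limit, and set $v_j:=u_j-u$. The distributions $\Delta v_j$ have locally bounded total variation, so that
$$\int\varphi|\nabla v_j|^2=-\int v_j\nabla\varphi\cdot\nabla v_j-\int\varphi\,v_j\,d(\Delta v_j)\to0$$
for every test function $\varphi$. Hence \eqref{system} passes to the limit. The last assertion follows from Lemma \ref{lemma:collapse} and interior estimates for $\Delta u_j=-f_j$.
\end{proof}

Convergence of solutions will always be understood in this sense.

\subsubsection{A second order identity}

Write $g:=-2fV=\dv T$. The symmetry of $T$ gives $\partial_d^2T_{dd}-\partial_i\partial_lT_{il}=\partial_dg_d-\partial_ig_i$. That is, in every orthonormal system of coordinates,
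\begin{equation}\label{second}
\Delta|V|^2=2\,\partial_d^2|V'|^2+2\,\partial_i\partial_l(V_iV_l)+\partial_dg_d-\partial_ig_i.
\end{equation}
Let $u\in\s_\eta(B(x,r))$ and $r/2\le s\le r$. The difference of the normalized indicator functions of $B(x,s)$ and $B(x,r)$ is $\Delta\psi$, where $\psi\in C^{1,1}$ is radial about $x$, vanishes outside $B(x,r)$, and satisfies $|\nabla^2\psi|\le Cr^{-d}$. Test \eqref{second} with $\psi$, choosing for $e_d$ a direction which attains $\tau(x,r)$. We obtain the {\bf drift estimate}
\begin{equation}\label{drift}
|m(x,s)-m(x,r)|\le C\big(\tau(x,r)+\eta r\big).
\end{equation}
At both radii, $M$ is within $C\tau(x,r)^{1/2}$ of $m\,e_d\otimes e_d$. Hence also
\begin{equation}\label{driftM}
|M(x,s)-M(x,r)|\le C\big(\tau(x,r)^{1/2}+\eta r\big).
\end{equation}

\subsection{Scheme of the proof}

In Step 1 we show that if the tilt is small, compared with $\lambda$, on all balls of deficit at most $\lambda$, then it decays with the radius on balls of somewhat smaller deficit. In Step 2 we use the Green function to verify this hypothesis for $\s_0(\ree)$ and small $\lambda$. It follows that all blow-ups of solutions are flat, so that the tilt of a solution is small on {\it every} small ball. In Step 3 we feed this information back into Step 1, now with $\lambda$ close to $1$, and obtain the continuity of $V\otimes V$. In Step 4 we deduce the structure of $\mu$.

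\subsection{Step 1: Induction on the deficit}

\begin{lemma}\label{lemma:linear}
Let $D$ be a ball or $\ree$. Suppose that $u_j\in\s_{\eta_j}(D)$ converge to a flat solution with $V=a\sgn(x_d-t)e_d$, $a>0$. Let $0<\eps_j\to0$ and $\eta_j=o(\eps_j)$. Assume that $V_j'/\eps_j$ is bounded in $L^2_\loc(D)$, and that for every compact $F\subset D$,
\begin{equation}\label{noconc}
\lim_{s\to0}\,\limsup_{j\to\infty}\ \eps_j^{-2}\int_{F\cap\{|x_d-t|<s\}}|V_j'|^2=0.
\end{equation}
Then, along a subsequence, $V_j'/\eps_j\to Y/V_d$ in $L^2_\loc(D)$, where $Y:D\to\RR^n$ is harmonic in all of $D$. Along this subsequence, for $B(x,r)\Subset D$,
\begin{equation}\label{tiltlimit}
\limsup_{j\to\infty}\eps_j^{-2}\tau_j(x,r)\le a^{-2}\fint_{B(x,r)}|Y-Y(x)|^2.
\end{equation}
\end{lemma}

\begin{proof}
Locally off the fold, Lemma \ref{lemma:compact} shows that $V_j$ differs from a harmonic field by $O(\eta_j)$. Together with \eqref{noconc}, this gives the stated convergence, with $Y$ harmonic off the fold. The first $n$ equations of $\dv T=g$ read
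$$2\,\partial_d(V_iV_d)+2\,\partial_l(V_iV_l)-\partial_i|V|^2=g_i.$$
Applying them to $u_j$ and dividing by $\eps_j$, we find that $\nabla'(|V_j|^2/\eps_j)\to2\partial_dY$ as distributions. By \eqref{second}, $\Delta(|V_j|^2/\eps_j)\to0$. Therefore $\partial_d\Delta Y=0$. Since $\Delta Y$ is supported in $\{x_d=t\}$, it vanishes.

The distance from $V_j$ to the line spanned by $(\eps_j\xi,1)$ is at most $|V_j'-\eps_j(V_j)_d\,\xi|$. The choice $\xi=Y(x)/a^2$ gives \eqref{tiltlimit}.
\end{proof}

\begin{lemma}\label{lemma:decay}
There is a $\gamma=\gamma(n)\in(0,1/2)$ such that for each $a>0$ there is a $\delta>0$ with the following property. Let $0<\sigma\le\delta$ and $u\in\s_\sigma(B_1)$. If $m(0,1)\ge a$, and if $\tau(y,s)\le\sigma$ for all $B(y,s)\subset B_1$ with $s\ge\delta$, then $\tau(0,\gamma)\le\sigma/2$.
\end{lemma}

\begin{proof}
Choose $\gamma$ so that $\fint_{B_\gamma}|Y-Y(0)|^2\le\frac14\fint_{B_1}|Y|^2$ for all harmonic $Y$. Suppose that there are counterexamples $u_j$, with $\sigma_j=:\eps_j^2\le\delta_j\to0$. Rotate so that $e_d$ attains $\tau_j(0,1)$. A subsequence converges to a flat solution with $V=b\sgn(x_d-t)e_d$ and $b^2\ge a$.

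Let us verify \eqref{noconc}. Let $\rho:=\dist(F,\partial B_1)/2$, and fix $s=2^{-k}\rho$. For large $j$, all the balls $B(y,s')$ with $y\in F$ and $s\le s'\le\rho$ satisfy $m_j\ge a/2$ and $\tau_j\le\sigma_j$. For unit vectors $e,\tilde e$ we have $|\xi|\sin\angle(e,\tilde e)\le|\xi^{\perp e}|+|\xi^{\perp\tilde e}|$. Hence the optimal lines of consecutive balls in the chain $B_1,\,B(y,\rho),\,B(y,\rho/2),\dots,B(y,s)$ make an angle at most $C_{a,\rho}\,\eps_j$. Consequently,
$$\fint_{B(y,s)}|V_j'|^2\le C_{a,\rho}\,(k+1)^2\eps_j^2.$$
The set $F\cap\{|x_d-t|<s\}$ is covered by $Cs^{-n}$ such balls. The upper limit in \eqref{noconc} is therefore at most $C_{a,\rho}(k+1)^22^{-k}$, which tends to $0$.

Lemma \ref{lemma:linear} now provides a harmonic $Y$ with $\fint_{B_1}|Y|^2\le b^2$. By \eqref{tiltlimit}, $\limsup\tau_j(0,\gamma)/\sigma_j\le1/4$, a contradiction.
\end{proof}

The hypothesis of Lemma \ref{lemma:decay} involves balls smaller than the one in its conclusion, so the lemma cannot be iterated at a single point. We iterate it on all balls at once, lowering the admissible deficit at each stage.

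\begin{lemma}\label{lemma:induction}
For each $a\in(0,1)$ there are constants $\kappa_a,C_a>0$ with the following property. Let $0<\lambda\le1-a$, $0<\sigma\le\kappa_a\lambda$, and $u\in\s_\eta(B_R)$, with $\eta R\le\sigma$. Suppose that every ball in $B_R$ with deficit at most $\lambda$ has tilt at most $\sigma$. Set $\sigma_k:=2^{-k}\sigma$, $L_0:=1$, and $L_{k+1}:=3L_k\lambda/\sigma_k$. Then, for every $k\ge0$,
\begin{equation}\label{induction}
B(x,L_kr)\subset B_R,\quad q(x,r)\le\lambda-C_a\,\sigma\log(\lambda/\sigma)\quad\Longrightarrow\quad\tau(x,r)\le\sigma_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa_a:=\min(\gamma,\delta,1/3)$, with $\gamma$ and $\delta$ as in Lemma \ref{lemma:decay}. Put
$$h_k:=\sigma_k\log(\lambda/\sigma_k),\qquad\lambda_0:=\lambda,\qquad\lambda_{k+1}:=\lambda_k-Ah_k,$$
where $A=A(n,a)$ is large. Since $\sum_kh_k\le Ch_0$, it suffices to prove \eqref{induction} with the condition $q(x,r)\le\lambda_k$ in place of the stated one. For $k=0$ this is the hypothesis.

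Assume it for $k$, and suppose that $B(x,L_{k+1}r)\subset B_R$ and $q(x,r)\le\lambda_{k+1}$. Set $\rho:=r/\gamma$ and $\rho^*:=r\lambda/\sigma_k\ge\rho$. If $y\in B(x,\rho)$ and $s\le2\rho^*$, then $B(y,L_ks)\subset B_R$, and $\eta s\le\sigma/L_k\le\sigma_k$. Thus, by the induction hypothesis and \eqref{drift},
\begin{equation}\label{slow}
|q(y,s_1)-q(y,s_2)|\le C\sigma_k\big(1+\log(s_2/s_1)\big)
\end{equation}
whenever $q(y,\cdot)\le\lambda_k$ on $[s_1,s_2]\subset(0,2\rho^*]$. Since $q$ is continuous in the radius, \eqref{slow} applies for as long as the bound that it produces stays below $\lambda_k$. For $A$ large, we first obtain $q(x,s)\le\lambda_{k+1}+Ch_k$ for $r\le s\le2\rho^*$. Next we move the center. As $1-|V|^2\ge0$ and $\rho/\rho^*=\sigma_k/(\gamma\lambda)$,
$$q(y,\rho^*)\le(1+\rho/\rho^*)^d\,q(x,\rho^*+\rho)\le\lambda_{k+1}+Ch_k,\qquad y\in B(x,\rho).$$
Finally we decrease the radius, using \eqref{slow} again, to get
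$$q(y,s)\le\lambda_{k+1}+C_\delta h_k<\lambda_k,\qquad\delta\rho\le s\le\rho^*.$$
The constants $C$ and $C_\delta$ here do not depend on $A$. Hence every $B(y,s)\subset B(x,\rho)$ with $s\ge\delta\rho$ has tilt at most $\sigma_k$. Also $m(x,\rho)\ge1-\lambda\ge a$. Lemma \ref{lemma:decay}, applied to $u_{x,\rho}$, gives $\tau(x,r)\le\sigma_{k+1}$.
\end{proof}

\subsection{Step 2: The Green function estimate}

In this step we work in $\s_0(\ree)$. Given a system of coordinates, set
$$w:=1-|V|^2+2|V'|^2,\qquad b_{il}:=(1-|V|^2)\delta_{il}+2V_iV_l.$$
Because $|V|\le1$, we have $0\le(b_{il})\le wI$. Identity \eqref{second} becomes
\begin{equation}\label{adjoint}
\partial_d^2w+\partial_i\partial_lb_{il}=0.
\end{equation}
This equation holds across the support of $\mu$, and it transports estimates in the vertical direction.

\begin{lemma}\label{lemma:prop}
Let $h,\chi$ be smooth, with $\chi\ge0$. Suppose that $\{h\ge0\}\cap\supp\chi$ is compact, and that $\partial_dh\ne0$ on this set. Then, for every $u\in\s_0(\ree)$,
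$$\int_{\{h>0\}}\chi\,w\le C_{h,\chi}\int_{\{h>0\}\cap\,\supp\nabla\chi}w.$$
\end{lemma}

\begin{proof}
Let $\phi(s):=e^{As}-1-As$ for $s\ge0$, and $\phi(s):=0$ for $s<0$. Then $\psi:=\chi\,\phi(h)$ is $C^{1,1}$ and compactly supported. On $\{h>0\}$, since $0\le(b_{il})\le wI$,
$$w\,\partial_d^2\psi+b_{il}\,\partial_i\partial_l\psi\ge\chi w\big(\phi''(h)(\partial_dh)^2-C_{h,\chi}\,\phi'(h)\big)-C_{A,h,\chi}\,w\,1_{\supp\nabla\chi}.$$
As $\phi''\ge\max(A\phi',A^2)$ on $(0,\infty)$, the expression in parentheses is at least $1$ on $\supp\chi$ when $A$ is large. By \eqref{adjoint}, the left hand side has integral zero.
\end{proof}

\begin{lemma}\label{lemma:UC}
If $u\in\s_0(\ree)$ and $|V|=1$ a.e.\ in some ball, then $u$ is flat.
\end{lemma}

\begin{proof}
Let $z$ be a Lebesgue point of $V$ in that ball. By Lemma \ref{lemma:collapse}, $u$ is harmonic near $z$. There $2|\nabla V|^2=\Delta|V|^2=0$, so we may assume that $V=e_d$ near $z$. It suffices to show that $w=0$ a.e. If not, let $B(z,\rho)$ be the largest ball centered at $z$ in which $w=0$ a.e. In this ball, $V=\sgn(x_d-t)e_d$ with $t<z_d$. We reach a contradiction by showing that $w$ vanishes near every $y\in\partial B(z,\rho)$.

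\smallskip
\noindent{\bf Case 1}: $y_d\ne z_d$. For small $s$, apply Lemma \ref{lemma:prop} with
$$h(x)=\rho^2-|x-z|^2-|x-y|^2+s^2/2,$$
and with $\chi\in C_0^\infty(B(y,2s))$ equal to $1$ on $B(y,s)$. Then $\{h>0\}\cap\supp\nabla\chi$ is contained in $B(z,\rho)$, and $h(y)>0$. Hence $w=0$ near $y$.

\smallskip
\noindent{\bf Case 2}: $y_d=z_d$. Since $y_d>t$, any limit $v$ of $u_{y,r}$, as $r\to0$, equals $x_d$ on the half-space $\{x\cdot(y-z)\le0\}$. This half-space contains the line $\RR e_d$. As $v$ is $1$-Lipschitz,
$$R-|x-Re_d|\le v(x)\le-R+|x+Re_d|,\qquad x\in\ree,\ R>0.$$
Letting $R\to\infty$, we get $v\equiv x_d$. By Lemma \ref{lemma:collapse}, $u$ is harmonic near $y$, and then $V=e_d$ near $y$ by analyticity.
\end{proof}

We come to the main estimate.

\begin{lemma}\label{lemma:Green}
For each $\kappa>0$ there is a $\lambda_\kappa>0$ such that, for all $u\in\s_0(\ree)$,
$$q(x,r)\le\lambda_\kappa\quad\Longrightarrow\quad\tau(x,r)\le\kappa\,q(x,r).$$
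\end{lemma}

\begin{proof}
Otherwise, after rescaling, there are $u_j\in\s_0(\ree)$ with $\eps_j^2:=q_j(0,1)\to0$ and $\tau_j(0,1)>\kappa\eps_j^2$. By Lemma \ref{lemma:UC}, $\eps_j>0$, and a subsequence converges to a flat solution with $V=\sgn(x_d-t)e_d$. Reversing $e_d$ if necessary, we may assume that $t\le0$. Let $U:=\{x_d>t\}$ and $B^*:=B(e_d/2,1/4)\subset U\cap B_1$. After rotating $u_j$ by rotations which tend to the identity, we may also assume that $V_j'(x_j)=0$ at some points $x_j\to e_d/2$.

Let $\Omega\Subset U$ be a ball containing $\overline{B^*}$, with Green function $G$. For large $j$, $u_j$ is harmonic near $\overline\Omega$. There, $1-|V_j|^2$ is non-negative and has Laplacian $-2|\nabla V_j|^2$, so that
\begin{equation}\label{Green}
2\int_\Omega|\nabla V_j(y)|^2\,G(x,y)\,dy\le1-|V_j(x)|^2,\qquad x\in\Omega.
\end{equation}
We average this over $x\in B^*$, and we also apply the mean value inequality to the superharmonic function $1-|V_j|^2$ along chains of balls. As $\Omega$ is arbitrary, it follows that for every compact $F\subset U$ and all large $j$,
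$$\int_F\big(|\nabla V_j|^2+1-|V_j|^2\big)\le C_F\,\eps_j^2.$$
Since $V_j'(x_j)=0$, interior estimates give $\int_Fw_j\le C_F\,\eps_j^2$.

We now carry this bound across the fold. Given $R\ge1$, apply Lemma \ref{lemma:prop} with $h=x_d+2R-|x'|^2/R$, and with $\chi=\chi(x_d)$ equal to $1$ for $x_d\le R$ and to $0$ for $x_d\ge2R$. For large $j$ we obtain
\begin{equation}\label{across}
\int_{B_R}w_j\le C_R\,\eps_j^2.
\end{equation}
For $\varphi\in C_0^\infty(\RR^n)$, consider the functions $s\mapsto\eps_j^{-2}\int\varphi(x')\,w_j(x',s)\,dx'$. By \eqref{adjoint} and \eqref{across}, these functions and their second derivatives are bounded in $L^1_\loc(\RR)$. They are therefore locally uniformly bounded, which proves \eqref{noconc}. Let $Y$ be the entire harmonic field given by Lemma \ref{lemma:linear}.

Along a further subsequence, $\eps_j^{-2}(1-|V_j|^2)$ converges weakly to a measure $\omega\ge0$. By \eqref{second},
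$$-\Delta\omega=2\,\partial_d^2|Y|^2+2\,\partial_i\partial_l(Y_iY_l)\qquad\text{in }\ree,$$
and the right hand side is real analytic. Locally in $U$, the harmonic function $1-(V_j)_d$ lies between $0$ and $w_j$, so its gradient is $O(\eps_j^2)$. Hence, in $U$,
$$-\Delta\omega=\lim_{j\to\infty}2\eps_j^{-2}|\nabla V_j|^2=2|\nabla Y|^2.$$
By analyticity, $-\Delta\omega=2|\nabla Y|^2$ throughout $\ree$. In particular, $\omega$ is a smooth non-negative function. We may thus repeat \eqref{Green}, this time in arbitrarily large balls, to get
$$2\int_{\ree}|\nabla Y(y)|^2\,|\Gamma(y)|\,dy\le\omega(0)<\infty.$$
The spherical means of the subharmonic function $|\nabla Y|^2$ are non-decreasing, and $\Gamma$ is not integrable at infinity. Therefore $Y$ is constant. Now \eqref{tiltlimit} gives $\tau_j(0,1)=o(\eps_j^2)$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:flat}
Every $u\in\s_0(\ree)$ is flat. Consequently, for each $\sigma>0$ there is an $r_\sigma\in(0,1/4)$ such that $\tau(x,r)\le\sigma$ whenever $u\in\s_1(B_1)$, $x\in B_{3/4}$ and $r\le r_\sigma$.
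\end{lemma}

\begin{proof}
We may assume that $\|V\|_\infty=1$. Take $a=1/2$ in Lemma \ref{lemma:induction}, and fix $\kappa\le\kappa_a$ with $C_a\kappa\log(1/\kappa)\le1/2$. Let $\lambda:=\min(\lambda_\kappa,1/2)$. By Lemma \ref{lemma:Green}, the hypothesis of Lemma \ref{lemma:induction} holds with $\sigma=\kappa\lambda$, for every $R$. Letting $R\to\infty$ and then $k\to\infty$, we find that every ball of deficit at most $\lambda/2$ has tilt zero. Since $\|V\|_\infty=1$, there is a ball with $q(x,r)<\lambda/2$. By \eqref{drift} and continuity, $q(x,s)=q(x,r)$ for all $s\ge r$. Thus $\tau(x,s)=0$ for all $s\ge r$, and $u$ is flat. The second assertion follows from the first by rescaling and Lemma \ref{lemma:compact}.
\end{proof}

\subsection{Step 3: Continuity of the stress}

\begin{lemma}\label{lemma:cont}
If $u\in\s_1(B_1)$, then $V\otimes V$ agrees a.e.\ in $B_{1/2}$ with a continuous function $M$, whose modulus of continuity depends only on $n$.
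\end{lemma}

\begin{proof}
Fix $a\in(0,1/4)$. Let $\sigma=\sigma(n,a)$ be small, and let $R:=\min(r_\sigma,\sigma)$. Given $x\in B_{1/2}$, Lemma \ref{lemma:flat} allows us to apply Lemma \ref{lemma:induction} in $B(x,R)$, with $\lambda=1-a$. For small $\sigma$ it gives $\tau(x,r)\le\sigma_k$ whenever $r\le R/L_k$ and $m(x,r)\ge2a$. Note also that $R/L_k\le\sigma_k$. Consider any interval of radii in $(0,R]$ on which $m(x,\cdot)\ge2a$. By \eqref{drift} and \eqref{driftM}, the oscillations of $m(x,\cdot)$ and $M(x,\cdot)$ on this interval are at most
$$C\sum_{k\ge0}\sigma_k^{1/2}\log(3/\sigma_k)\le a,$$
provided that $\sigma$ is small. Thus, if $m(x,r)\ge4a$ for one $r\le R$, then by continuity $m(x,\cdot)\ge3a$ on all of $(0,R]$, and $M(x,\cdot)$ oscillates there by at most $a$. Otherwise, $|M(x,\cdot)|\le4a$ on $(0,R]$. In either case,
$$|M(x,r)-M(x,R)|\le8a,\qquad x\in B_{1/2},\ 0<r\le R.$$
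Since $M(\cdot,R)$ is $C/R$-Lipschitz and $a$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Step 4: The structure of $\mu$}

Let $u$ be a locally Lipschitz solution in $D$. By Lemma \ref{lemma:Lip}, this includes the function in Theorem \ref{theor:main}. By Lemma \ref{lemma:cont} and scaling, $M=V\otimes V$ is continuous, and so is $\theta=2|V|$. Near each point of $D\setminus Z$ we can write $M=p\otimes p$, with $p$ continuous, non-vanishing, and unique up to sign. Then $V=\pm p$ a.e. Off $\supp\mu$ we have $\Delta u=-f$, so that $u$ is $C^2$ there.

Let $x_0\in\Sigma$, and choose coordinates so that $p(x_0)$ is a positive multiple of $e_d$. Suppose that $x_j\in\Sigma$, that $x_j\to x$ with $x$ near $x_0$, and that $r_j\to0$. Every limit of $u_{x_j,r_j}$ is flat, with gradient $\pm p(x)$. By Lemma \ref{lemma:compact}, its fold contains the origin. Hence
\begin{equation}\label{blowup}
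u_{x_j,r_j}(\zeta)\to|p(x)\cdot\zeta|,\qquad\text{locally uniformly in }\zeta.
\end{equation}
Let $y_j\in\Sigma$ also tend to $x$, with $r_j:=|y_j-x_j|>0$ and $(y_j-x_j)/r_j\to\zeta$. Applying \eqref{blowup} with centers $x_j$, and then with centers $y_j$, we see that both $(u(y_j)-u(x_j))/r_j$ and its negative tend to $|p(x)\cdot\zeta|$. Therefore
\begin{equation}\label{Whitney}
|p(x)\cdot(y-z)|+|u(y)-u(z)|=o(|y-z|)\qquad\text{as }y,z\to x\text{ in }\Sigma.
\end{equation}

Consider the cylinder $\{|x'-x_0'|<r,\ |x_d-(x_0)_d|<r\}$, with $r$ small. By \eqref{blowup}, $u$ has an interior minimum on each of its vertical segments. The minimum point belongs to $\Sigma$, since off $\Sigma$ we have $\partial_du=\pm p_d\ne0$. By \eqref{Whitney}, within the cylinder $\Sigma$ is the graph of a Lipschitz function over the whole base. This function is everywhere differentiable, with normal $p$, so it is $C^1$. Also by \eqref{Whitney}, $u$ equals a constant $c$ on the graph. We have $V=p$ above the graph and $V=-p$ below it.

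Define $h:=u-c$ above the graph and $h:=c-u$ below it. Then $h\in C^1$, $\nabla h=p$, and
\begin{equation}\label{unfold}
u=c+|h|,\qquad\Delta h=-f\sgn h.
\end{equation}
The equation holds across the graph, because the graph is $C^1$ and $\nabla h$ is continuous. Thus $h\in W^{2,s}_\loc$ for every $s<\infty$. It follows that $\Sigma=\{h=0\}$ is $C^{1,\alpha}$ for every $\alpha<1$, and that $\mu=\Delta|h|+f=2|\nabla h|\,H^n|_\Sigma$ in the cylinder. This proves \eqref{structure} on $D\setminus Z$.

It remains to consider $Z$. We have shown that, locally in $D\setminus Z$, the field $p$ is a gradient of class $W^{1,2}$ with $|\dv p|=|f|$. For $\eps>0$, let
$$p_\eps:=(1-\eps/|p|)_+\,p.$$
This field is defined up to sign, and vanishes near $Z$. For $\psi\in C_0^\infty(D)$,
\begin{equation}\label{outer}
\int\nabla p:\nabla(\psi p_\eps)=\int\dv p\ \dv(\psi p_\eps).
\end{equation}
Indeed, the integrands do not depend on the choice of sign, so a partition of unity reduces \eqref{outer} to the usual identity for a single-valued gradient. The map $p\mapsto p_\eps$ has a symmetric derivative lying between $0$ and $I$. Hence $\nabla p:\nabla p_\eps\ge|\nabla p_\eps|^2$. Moreover, $p_\eps\cdot\partial_kp=|p_\eps|\,\partial_k|p_\eps|$ for each $k$. Taking $\psi=\varphi^2$ and using Young's inequality, we obtain
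$$\int\varphi^2|\nabla p_\eps|^2\le C\int\big(|\nabla\varphi|^2|V|^2+\varphi^2f^2\big).$$
Letting $\eps\to0$, we conclude that
\begin{equation}\label{Sobolev}
1_{D\setminus Z}\,|\nabla p|\in L^2_\loc(D),\qquad|V|\in W^{1,2}_\loc(D).
\end{equation}
Finally, $\chi_\eps:=(1-\eps/|V|)_+$ is continuous and belongs to $W^{1,2}_\loc$, so that
$$\dv(\chi_\eps V)=\chi_\eps(\mu-f)+V\cdot\nabla\chi_\eps.$$
The last term is bounded by $1_{\{|V|>\eps\}}\,\eps|V|^{-1}\big|\nabla|V|\big|$, which tends to $0$ in $L^1_\loc$ by dominated convergence. Since $\chi_\eps V\to V$ and $\chi_\eps\to1_{D\setminus Z}$, we get $\mu-f=1_{D\setminus Z}(\mu-f)$. That is, $\mu|_Z=1_Zf\,dx$, and Theorem \ref{theor:main} is proved. \qed

\section{Proof of Theorem \ref{theor:harmonic} and Corollary \ref{cor:refl}}

In this section $u$ is a non-constant, locally Lipschitz solution with $f=0$, in a connected open set $D$. By \eqref{unfold}, $p$ is harmonic in $D\setminus Z$ and $\Sigma$ is analytic. By Step 4, $\mu(Z)=0$. The continuous function $|V|\ge0$ is subharmonic where it is positive, hence in all of $D$.

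\subsection{The frequency function}

In $D\setminus Z$ the matrix $\nabla p$ is symmetric and trace free. We extend it by zero to $Z$. We claim that, for all test functions $\psi$ and test fields $X$,
\begin{equation}\label{variations}
\int\psi|\nabla p|^2=-\frac12\int\nabla\psi\cdot\nabla|V|^2,\qquad\int\big(2(\nabla p)^2-|\nabla p|^2I\big):\nabla X=0.
\end{equation}
The first identity follows from \eqref{outer} and \eqref{Sobolev}, as $\eps\to0$. For the second, recall that Jacobian minors are divergences. Thus, for every $W^{1,2}_\loc$ field $v$,
$$\int\sum_{k_1,k_2,k_3=1}^d\det\frac{\partial(X_{k_1},v_{k_2},v_{k_3})}{\partial(x_{k_1},x_{k_2},x_{k_3})}=0.$$
The integrand is linear in $X$ and even in $v$, so by a partition of unity we may take $v=p_\eps$. When $\nabla v$ is symmetric and trace free, the integrand equals $(2(\nabla v)^2-|\nabla v|^2I):\nabla X$. Letting $\eps\to0$ proves the claim.

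These are the two identities on which Almgren's monotonicity formula rests (cf.\ \cite[Section 3]{DLS}). Let
$$H(x,r):=\fint_{\partial B(x,r)}|V|^2,\qquad E(r):=\int_{B(x,r)}|\nabla p|^2,\qquad N(x,r):=\frac{r\,\partial_rH(x,r)}{2H(x,r)}.$$
Radial choices of $\psi$ and $X$ in \eqref{variations} give, for a.e.\ $r$,
$$E(r)=\int_{\partial B(x,r)}p\cdot\partial_rp,\qquad\big(r^{1-n}E\big)'=2r^{1-n}\int_{\partial B(x,r)}|\partial_rp|^2.$$
Hence $N=rE/\int_{\partial B(x,r)}|p|^2$. By the Cauchy-Schwarz inequality, $N$ is non-decreasing in $r$ wherever $H>0$. If $N$ is constant, then $r\partial_rp=Np$, and $M$ is homogeneous of degree $2N$ about $x$. Monotonicity gives a doubling inequality for $H$. As $D$ is connected and $V\not\equiv0$, it follows that $H$ never vanishes.

Let $x\in Z$, $N:=N(x,0+)$ and $r_j\to0$, and consider the solutions $u_{x,r_j}/H(x,r_j)^{1/2}$. By doubling and the subharmonicity of $|V|$, they are uniformly Lipschitz on each ball. By Lemmas \ref{lemma:compact} and \ref{lemma:cont}, a subsequence converges to an entire solution, which we call a {\bf tangent} at $x$, and the matrices $M_j$ converge locally uniformly. The tangent has $H(0,s)=s^{2N}$, so its matrix $M$ is non-zero and homogeneous of degree $2N$. It is also continuous and vanishes at the origin. Hence $N>0$.

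\subsection{Dimension reduction}

Consider an entire solution for which $M\not\equiv0$ is homogeneous of degree $2N>0$. Let $L\subset Z$ be the subspace of directions in which $M$ is translation invariant. Then
\begin{equation}\label{spine}
\dim L\le n-1.
\end{equation}
Otherwise $p$ would depend on one variable, and, being curl and divergence free, would be locally constant off $Z$. This is incompatible with $N>0$.

Suppose that $y\in Z\setminus L$. Since $H(y,r)=O(r^{2N})$ as $r\to\infty$, we have $N(y,0+)\le N$. By homogeneity, the matrix of any tangent at $y$ is invariant under $L+\RR y$. After finitely many such steps we reach a homogeneous solution with $Z=L$, whose frequency $N'$ lies in $(0,N]$. If $\dim L\le n-2$, then $\ree\setminus L$ is simply connected, so $p$ is single-valued. It extends harmonically across $L$, and $N'$ is an integer. If $\dim L=n-1$, then in polar coordinates on $L^\perp$ we have $p=\rho^{N'}\phi(\vartheta)$, where $\phi''+(N')^2\phi=0$ and $\phi$ is $4\pi$-periodic. Thus $2N'$ is an integer. In both cases $N\ge1/2$. Returning to $u$, we have proved that
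\begin{equation}\label{gap}
N(x,0+)\ge1/2,\qquad x\in Z.
\end{equation}

The dimension bound follows by Federer's argument \cite[Appendix A]{Si}. Suppose that $H^s(Z)>0$ for some $s>n-1$. Take a tangent at a point where $Z$ has positive upper density with respect to the Hausdorff content $H^s_\infty$. Since the matrices $M_j$ converge locally uniformly, the zero set of the tangent again has positive $H^s$ measure. By \eqref{spine}, we may repeat this at a density point outside $L$. Each repetition increases $\dim L$, which eventually contradicts \eqref{spine}.

\subsection{The H\"older estimate}

By scaling and subharmonicity, it suffices to assume that $|V|\le1$ in $B_1$, and to bound the left hand side of \eqref{holder} by $C|x-y|^{1/2}$ for $x,y\in B_{1/2}$. If $z\in Z\cap B_{3/4}$, then $H(z,s)/s$ is non-decreasing, by \eqref{gap}. Hence $|V|\le Cs^{1/2}$ in $B(z,s)$ for $s\le1/8$. Let $\rho:=\min(\dist(x,Z),1/16)$. It follows that $|V|\le Cs^{1/2}$ in $B(x,s)\cap B_1$ for every $s\ge\rho$. If $|x-y|\ge\rho/2$, we take $s=2|x-y|$. Otherwise we use that $p$ is single-valued and harmonic in $B(x,\rho)$, so that
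$$|p(x)-p(y)|\le C\rho^{-1/2}|x-y|\le C|x-y|^{1/2}.$$
This completes the proof of Theorem \ref{theor:harmonic}. \qed

\subsection{Reflectionless measures}

Let $\mu$ be as in Corollary \ref{cor:refl}, and let $R>1$ be so large that $\mu(B_R)>0$. The left hand side of \eqref{refl} is linear in $\varphi$ and vanishes when $\int\varphi\,d\mu=0$. It therefore equals $c_R\int\varphi\,d\mu$ for some vector $c_R$. In other words, $\mu|_{B_R}$ is critical in $B_R$, for the harmonic field $Q_R$ with
$$\nabla Q_R(x)=c_R-\int_{|y|\ge R}\big(K(x-y)-K(-y)\big)\,d\mu(y).$$
The corresponding solution has gradient
$$V(x)=b_R+\int\big(K(x-y)-1_{\{|y|\ge1\}}K(-y)\big)\,d\mu(y),$$
where $b_R$ is a constant vector. By \eqref{cross}, adding a constant vector $b$ to $V$ changes $\dv T(V)$ by $2b\mu$. Hence $b_R=b$ does not depend on $R$, and $V$ is the gradient of an entire, locally Lipschitz solution with $f=0$. Moreover,
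$$\fint_{B_R}|V|\le|b|+C\,\frac{\mu(B_{2R})}{R^n}+C\int_{1\le|y|<2R}\frac{d\mu}{|y|^n}+CR\int_{|y|\ge2R}\frac{d\mu}{|y|^{n+1}}=o(R^{1/2}).$$
Letting $r\to\infty$ in \eqref{holder}, we see that $V\otimes V$ is constant. The solution is therefore flat, and its Laplacian $\mu\ne0$ is a constant multiple of $H^n$ on the fold. \qed

\end{document}
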